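\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Graphs of logarithmic girth can embed coarsely into every
infinite-dimensional Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We construct a sequence of $3$-regular
graphs $G_n$ whose girth $g_n\to\infty$ is comparable both to the
diameter and to the logarithm of the number of vertices, and which
has two further properties:
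\begin{itemize}
\item $G_n$ embeds into a Hilbert space with distortion $o(g_n)$.

\item The union of the graphs $G_n$ embeds coarsely into a Hilbert
space, and hence into every infinite-dimensional Banach space.
\end{itemize}

The first property disproves the conjecture of Linial, London and
Rabinovich (1995) that the Euclidean distortion of a regular graph
of degree at least three is bounded below by a constant multiple
of its girth. The second was obtained by
Arzhantseva--Guentner--\v Spakula (2012) and Ostrovskii (2012) for
graphs whose girth is doubly logarithmic in the number of
vertices.\medskip

The construction starts from the graph of words that satisfy all
but one of the equations of a Tanner code twisted by random
permutations.

\section{Introduction}

We begin with terminology. Logarithms are natural, and Banach
spaces are real.

\begin{definition}
A graph $G$ is regarded as a metric space with its path distance
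$\dist_G$, which is infinite between different components. The
graph is {\it cubic} if all its vertices have degree $3$. Its {\it
girth} is the length of its shortest cycle. A walk is {\it
non-backtracking} if no two consecutive steps use the same edge.
\smallskip

For a finite metric space $(A,d)$ and a Banach space $X$, the {\it
distortion} $c_X(A)$ is the infimum of the numbers $\kappa$ for
which some $f:A\to X$ satisfies
\[d(x,y)\le\|f(x)-f(y)\|\le\kappa\, d(x,y)\qquad(x,y\in A).\]
We write $c_p$ in place of $c_{\ell_p}$.\smallskip

A map $f$ from a metric space $(A,d)$ to $X$ is a {\it coarse
embedding} if
\[\rho_1(d(x,y))\le\|f(x)-f(y)\|\le\rho_2(d(x,y))\qquad(x,y\in A)\]
for some non-decreasing $\rho_1,\rho_2:[0,\infty)\to[0,\infty)$
with $\rho_1$ unbounded. A metric space is {\it locally finite} if
all its balls are finite.
\end{definition}

A cubic graph with $N$ vertices has girth $O(\log N)$. Our main
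result says that graphs which attain this order can still be
embedded into $\ell_1$ with uniform control on all distances.

\begin{theorem}\label{T:main}
There are constants $c,C>0$ and finite connected cubic graphs
$G_n$, with $|V(G_n)|\to\infty$, such that $g_n=\girth(G_n)$
satisfies
\[g_n\ge c\log|V(G_n)|,\qquad \diam(G_n)\le Cg_n,\]
and there are maps $f_n:V(G_n)\to\ell_1$ with
\begin{equation}\label{E:main}
c\log\log\bigl(\dist_{G_n}(x,y)+e\bigr)\le
\|f_n(x)-f_n(y)\|_1\le\dist_{G_n}(x,y)
\end{equation}
for all $x,y\in V(G_n)$.
\end{theorem}

Linial, London and Rabinovich \cite{LLR95} conjectured that
$c_2(G)=\Omega(\girth(G))$ for regular graphs $G$ of degree at
least $3$; see \cite{LMN02}, where the lower bound
$\Omega(\sqrt{\girth(G)})$ is proved. The conjecture is false.

\begin{theorem}\label{T:dist}
The graphs of Theorem \ref{T:main} satisfy
\[c_2(G_n)=O\left(\frac{g_n}{\sqrt{\log\log g_n}}\right),\qquad
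c_1(G_n)=O\left(\frac{g_n}{\log\log g_n}\right).\]
\end{theorem}

To combine the graphs into one locally finite space, choose a
vertex $o_n$ in each $G_n$ and join $o_n$ to $o_{n+1}$ by an edge.
Call the resulting graph $G_\infty$.

\begin{theorem}\label{T:coarse}
The graph $G_\infty$ embeds coarsely into every
infinite-dimensional Banach space.
\end{theorem}

\begin{remark}
We do not determine the least possible Euclidean distortion of a
cubic graph of girth $g$. The lower bound $\sqrt g$ of
\cite{LMN02} is still far from the upper bound in Theorem
\ref{T:dist}.
\end{remark}

Earlier work is discussed in Section \ref{S:previous}.\medskip

The idea of the construction is as follows. Put a symbol from a
large alphabet on each edge of a graph $B$ of large girth, and
impose one equation at each vertex. Allow one equation to fail.
The failure can be moved to a neighbouring vertex by changing one
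symbol. This defines a covering graph of $B$, and the Hamming
distance separates its distant vertices. If the equations are
random, a long closed walk has to restore many symbols by
accident, provided that it crosses most edges of $B$. We use a
second graph to select only walks of that kind. The result has
logarithmic girth outside a very small set of vertices, and a
final modification removes this set.\medskip

The proof draws on (a) the codes of Tanner \cite{Tan81} and the
homology covers used in \cite{AGS12,Ost12b}; (b) the step-by-step
exposure of random permutations, as in \cite{BS87}; (c) Ramanujan
graphs \cite{LPS88} and the estimate for walks on expanders from
\cite{AKS87}; (d) the greedy addition of edges, as in \cite{ES63}.
Theorem \ref{T:coarse} also uses Ostrovskii's finite determination
theorem \cite{Ost12a}.

\section{Proof of the main theorem}

Most of the work goes into the following approximate version of
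Theorem \ref{T:main}.

\begin{proposition}\label{P:approx}
There is a constant $C$ such that, for arbitrarily large integers
$D$, there exist an integer $g$, a simple cubic graph $H$ with $N$
vertices, a set $W\subset V(H)$ and a map $F:V(H)\to\ell_1$ with
the following properties.
\begin{itemize}
\item[{\rm(a)}] $200D\le g$, \ $\log\log g\le CD$, \ and \
$300g\le\log N\le2000g$.

\item[{\rm(b)}] $|W|\le2^{-200D}N$, and every cycle of $H$ of
length at most $g$ meets $W$.

\item[{\rm(c)}] $\min\{\dist_H(a,b),D\}\le\|F(a)-F(b)\|_1\le
C\dist_H(a,b)$ for all $a,b\in V(H)$.
\end{itemize}
\end{proposition}

The graph $H$ need not be connected. We prove the proposition in
Sections \ref{S:cover}--\ref{S:assemble} and deduce Theorem
\ref{T:main} in Section \ref{S:repair}.

\subsection{Covers defined by equations at the vertices}\label{S:cover}

Let $B$ be a connected simple cubic graph with $r$ edges, and
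hence $2r/3$ vertices. Let $q\ge2$. For each vertex $v$ and each
edge $e\ni v$, fix a permutation $\pi_{v,e}$ of $\Z_q$. For
$x\in\Z_q^{E(B)}$ put
\[s_v(x)=\sum_{e\ni v}\pi_{v,e}(x_e)\in\Z_q.\]

A {\it state} over a vertex $u$ is a pair $(u,x)$ such that
$s_v(x)=0$ for all $v\ne u$. It is {\it charged} if $s_u(x)\ne0$.
There are exactly $q^{r/3+1}$ states over $u$, whatever the
permutations are. Indeed, take a spanning tree rooted at $u$. The
values on the $r/3+1$ edges outside the tree can be chosen freely,
and the equations then determine the other values, starting from
the leaves.\smallskip

A {\it step} from $(u,x)$ along an edge $e=uu'$ replaces $x_e$ by
the unique value for which $s_u$ vanishes. The result is a state
over $u'$, and the step from it along $e$ returns to $(u,x)$. Thus
states and steps form a covering graph $B(q,\pi)$ of $B$.

\begin{lemma}\label{L:convex}
Let $(u,x)$ and $(u',x')$ be states such that $x$ and $x'$ differ
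on exactly $k$ edges, where $k<\girth(B)$.
\begin{itemize}
\item[{\rm(i)}] If $u=u'$, then $x=x'$.

\item[{\rm(ii)}] If all states of $B(q,\pi)$ are charged, then the
two states are joined by a walk of length $k$.
\end{itemize}
\end{lemma}

\begin{proof}
The edges on which $x$ and $x'$ differ form a forest. At a leaf
$v$ of this forest we have $s_v(x)\ne s_v(x')$, so
$v\in\{u,u'\}$. Hence either $k=0$, or $u\ne u'$ and the forest is
a path from $u$ to $u'$. This proves (i).

For (ii) we use induction on $k$. If $k=0$, then $u=u'$, because
$x$ violates exactly one equation. If $k>0$, take the step from
$(u,x)$ along the first edge $e$ of the path. We have $s_u(x')=0$,
and $x$ agrees with $x'$ on the other two edges at $u$. So the new
value on $e$ is $x'_e$, and $k$ has decreased by one.
\end{proof}

\subsection{Random permutations}

Let $v_0,e_1,v_1,\dots,e_\ell,v_\ell$ be a non-backtracking walk
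in $B$. A state $(v_0,x^0)$ determines its lift $(v_t,x^t)$,
$0\le t\le\ell$. Step number $t$ crosses $e_t$ and produces $x^t$.
Write
\[y^t_{v,e}=\pi_{v,e}(x^t_e),\qquad y^t_v=(y^t_{v,e})_{e\ni v}.\]
The three entries of $y^t_v$ have sum zero whenever $v\ne v_t$.
\smallskip

Step $t$ is {\it new} if $x^t_{e_t}\ne x^s_{e_t}$ for all $s<t$,
and {\it old} otherwise. Let
\[S_t=\{y^s_{v_t,e}:\ s<t,\ e\ni v_t\}.\]
This set has at most $t+2$ elements. Step $t$ is {\it unlucky} if
it is new and
\begin{equation}\label{E:unlucky}
y^t_{v_t,e_t}\in\bigl(-S_t-S_t\bigr)\cup\bigl(S_t+S_t-S_t\bigr).
\end{equation}

\begin{lemma}\label{L:random}
{\rm(i)} Step $1$ is new if and only if $(v_0,x^0)$ is charged. If
a step $t<\ell$ is new and not unlucky, then step $t+1$ is new.

{\rm(ii)} Let $\ell<q$. Choose the permutations independently and
uniformly, and then choose a uniform state over $v_0$. This state
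is uncharged with probability $1/q$. For each integer $k\ge1$, the
probability that there are at least $k$ unlucky steps is at most
\[\left(\frac{2\ell(\ell+2)^3}{q-\ell}\right)^k.\]
\end{lemma}

\begin{proof}
(i) The first assertion is immediate. For the second, let $f$ be
the edge at $v_t$ other than $e_t$ and $e_{t+1}$. Then
\[y^t_{v_t,e_t}+y^{t+1}_{v_t,e_{t+1}}+y^{t-1}_{v_t,f}=0.\]
If step $t+1$ is old, the last two terms belong to $S_t$, and so
\eqref{E:unlucky} holds.\smallskip

(ii) The number of states over $v_0$ does not depend on $\pi$.
Therefore $(\pi,x^0)$ is uniform among the pairs for which
$(v_0,x^0)$ is a state. Every choice of $x^0$, and of an array
$y^0$ with zero sums at all $v\ne v_0$, comes from the same number
of systems $\pi$. It follows that the entries of $y^0_{v_0}$ are
independent and uniform, which gives the probability $1/q$. It
also follows that, given $x^0$ and $y^0$, the permutations are
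independent and uniform subject to $\pi_{v,e}(x^0_e)=y^0_{v,e}$.

Now reveal their values only as the walk needs them. At step $t$
the history determines $y^t_{v_{t-1},e_t}$. We reveal its preimage
$x^t_{e_t}$, and then the image of this preimage under
$\pi_{v_t,e_t}$. If the step is new, that image is conditionally
uniform on a set of at least $q-\ell$ values. At most
$2(\ell+2)^3$ values satisfy \eqref{E:unlucky}. So, given the
past, a step is unlucky with probability at most
$2(\ell+2)^3/(q-\ell)$. Sum over the at most $\ell^k$ choices of
$k$ steps.
\end{proof}

\subsection{Walks that return to their initial state}

The next lemma is deterministic. It shows that a walk which
frequently crosses most of $B$ can close up only through many
unlucky steps.

\begin{lemma}\label{L:return}
Let $r\ge200$, and let $\lambda,\Lambda$ be positive integers with
$\Lambda\ge r\lambda$. Suppose that $\ell\ge1$, that
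$(v_\ell,x^\ell)=(v_0,x^0)$, and that
\begin{itemize}
\item[{\rm(P1)}] any $\lambda$ consecutive steps cross at least
$9r/10$ different edges;

\item[{\rm(P2)}] $x^t_{e_t}\ne x^s_{e_t}$ whenever
$\max\{0,t-\Lambda\}\le s<t\le\ell$.
\end{itemize}
Then more than $r/200$ steps are unlucky.
\end{lemma}

\begin{proof}
Suppose that the number $k$ of unlucky steps is at most $r/200$.
The last step is old, since $x^\ell=x^0$. By (P2), all steps with
$t\le\Lambda$ are new; in particular $\ell>\Lambda$.

A {\it run} is a maximal sequence of consecutive old steps. By
Lemma \ref{L:random}(i), each run is immediately preceded by an
unlucky step. So there are at most $k$ runs. Call a vertex {\it
exceptional} if it is $v_0$, or if it is $v_t$ for a step $t$ that
is unlucky or is the last step of a run. There are at most $2k+1$
exceptional vertices.\medskip

\noindent{\bf Claim 1.} {\it Let $v$ be non-exceptional, and let
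$v_t\ne v$. Suppose that $(a_e)_{e\ni v}$ has sum zero and that
$a_e\in\{y^s_{v,e}:s\le t\}$ for each $e\ni v$. Then
$(a_e)_{e\ni v}=y^s_v$ for some $s\le t$.}\medskip

This is clear before the first visit to $v$. We check that it is
preserved by a visit, consisting of steps $j$ and $j+1$ with
$v_j=v$. If step $j$ is old, so is step $j+1$, because $v$ is not
exceptional. No new values then appear at $v$.

Suppose that step $j$ is new. It is not unlucky. Put
\[a=y^j_{v,e_j},\qquad b=y^{j+1}_{v,e_{j+1}}=-a-a',\]
where $a'\in S_j$ is the value on the third edge at $v$. Consider
a triple with sum zero that uses at least one of the two values
produced by this visit. If it uses $a$ and two earlier values,
then $a\in-S_j-S_j$. If it uses $b$ and two earlier values, then
$a\in S_j+S_j-S_j$. Both are excluded. So it uses both $a$ and
$b$, its third entry is $a'$, and it equals $y^{j+1}_v$. This
proves Claim 1.\medskip

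Call a time $\tau\in[\lambda,\ell]$ {\it clean} if the steps
$\tau-\lambda+1,\dots,\tau$ are all new. The time $\lambda$ is
clean. Let $\tau$ be the last clean time, and put
$\tau'=\min\{\ell,\tau+\Lambda-\lambda\}$.\medskip

\noindent{\bf Claim 2.} {\it There is a set $O$ of fewer than
$r/2$ edges that contains $e_t$ for every old step $t$ with
$\tau<t\le\tau'$.}\medskip

Let $O_0$ consist of the edges not crossed in steps
$\tau-\lambda+1,\dots,\tau$, together with the edges incident to
exceptional vertices. By (P1),
\[|O_0|\le\frac r{10}+3(2k+1)\le\frac{3r}{20}.\]
Enlarge $O_0$ by the following rule, for as long as possible: if
two edges at a vertex belong to the set, add the third. Let $O$ be
the result, and suppose that $m$ edges were added. The rule was
used at $m$ different vertices, and all edges at these vertices
lie in $O$. Thus $3m/2\le|O|=|O_0|+m$, which gives
$|O|\le3|O_0|<r/2$.

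We show by induction on $t$ that $O$ has the required property.
Let $t\in(\tau,\tau']$ be old, and put $v=v_{t-1}$. If $v$ is
exceptional, then $e_t\in O_0$. Otherwise step $t-1$ is old, by
Lemma \ref{L:random}(i). Hence $t-1>\tau$ and $e_{t-1}\in O$. Let
$f$ be the edge at $v$ other than $e_{t-1}$ and $e_t$. It is
enough to show that $f\in O$.

Suppose that $f\notin O$, and let $j<t$ be the last step before
$t$ that crosses $f$. Such a step exists, and $j>\tau-\lambda$,
because $f\notin O_0$. Step $j$ is new: this follows from the
cleanness of $\tau$ if $j\le\tau$, and from the induction
hypothesis if $j>\tau$. So the value $x^t_f$ does not occur on $f$
before time $j$.

On the other hand, steps $t-1$ and $t$ are old, so each entry of
$y^t_v$ has occurred on its edge by time $t-2$. Claim 1 gives
$s\le t-2$ with $y^s_v=y^t_v$. Looking at the edge $f$, we get
$s\ge j>\tau-\lambda\ge t-\Lambda$. Looking at $e_t$, we get
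$x^s_{e_t}=x^t_{e_t}$. This contradicts (P2) and proves Claim 2.
\medskip

Among the steps in $(\tau,\tau']$, no $\lambda$ consecutive ones
are all old, by Claim 2 and (P1). No $\lambda$ consecutive ones
are all new, by the choice of $\tau$. There are at most $k$ runs,
so
\[\tau'-\tau\le(2k+1)\lambda<\Lambda-\lambda.\]
Therefore $\tau'=\ell$.

Finally, take any edge crossed in steps
$\tau-\lambda+1,\dots,\tau$. Its last crossing in the whole walk
restores its initial value, and so is old. That crossing must come
after time $\tau$, and hence the edge belongs to $O$. By (P1) this
gives $|O|\ge9r/10$, a contradiction.
\end{proof}

\subsection{Selecting walks that cross most edges}

Every cubic graph has short cycles compared with its number of
edges. So (P1) cannot hold for all non-backtracking walks in $B$,
and we must select some of them.

\begin{lemma}\label{L:steer}
There is an integer $C_0$ such that the following objects exist
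for arbitrarily large $r$:
\begin{itemize}
\item a connected simple cubic graph $B$ with $r$ edges and
$\girth(B)\ge(\log r)/C_0$;

\item a connected simple cubic graph $K$ with
$|V(K)|\le e^{C_0r}$ and $\girth(K)>3r$;

\item a map $\varphi:V(K)\to V(B)$ and, for each oriented edge
$ab$ of $K$, a non-backtracking walk in $B$ from $\varphi(a)$ to
$\varphi(b)$ of length between $1$ and $C_0$, called its {\rm
trace}. Opposite orientations have opposite traces.
\end{itemize}
They can be chosen to have two properties.
\begin{itemize}
\item[{\rm(i)}] At each vertex of $K$, the traces of the three
outgoing edges begin with different edges of $B$. Consequently the
trace of a non-backtracking walk in $K$, defined by concatenation,
is non-backtracking.

\item[{\rm(ii)}] Call $a\in V(K)$ {\rm narrow} if some
non-backtracking walk of length $3r$ from $a$ has a trace that
crosses fewer than $9r/10$ different edges. The proportion of
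narrow vertices is at most $2^{-r}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following result of \cite{LPS88}. Fix a prime
$p\equiv1\pmod4$. For every large prime $p'\equiv1\pmod{4p}$, the
group $PSL_2(\mathbb F_{p'})$ is a quotient of a free group on
$(p+1)/2$ letters in such a way that
\begin{itemize}
\item no nonempty reduced word of length less than $2\log_pp'$
represents the identity;

\item the adjacency operator of the $(p+1)$-regular Cayley graph
has norm at most $2\sqrt p$ on functions of mean zero.
\end{itemize}

Fix $p$ so large that $(2\sqrt p+8)/(p-7)\le1/20$. Single out four
letters $t_0,t_1,t_2,t_3$, and let $S$ be the set of the remaining
letters and their inverses. Let $\Gamma$ be one of the above
groups. The operator $M$ that averages right translations by the
elements of $S$ has norm at most $1/20$ on the functions of mean
zero on $\Gamma$.\medskip

\noindent{\bf The graph $B$.} Fix a finite tree $J$ with $p+1$
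additional half-edges, called ports, so that every vertex has
degree $3$ when ports are counted. Label the ports by the letters
and their inverses. Do this so that, for some vertex $o$, the
ports $t_i$ and $t_i^{-1}$ lie in the $i$-th of the three branches
at $o$, for $i=1,2,3$.

Take a copy $J_\gamma$ of $J$ for each $\gamma\in\Gamma$, and join
the port $s$ of $J_\gamma$ to the port $s^{-1}$ of $J_{\gamma s}$.
This gives a connected cubic graph $B$. Its number of edges $r$ is
a fixed multiple of $|\Gamma|$, and its girth is at least that of
the Cayley graph. A reduced word $\omega$ determines a
non-backtracking walk from the vertex $o$ of $J_\gamma$ to the
vertex $o$ of $J_{\gamma\omega}$: pass through the ports indicated
by the letters, using the unique paths inside the trees.\medskip

\noindent{\bf The graph $K$.} By the prime number theorem for
arithmetic progressions, there is another group $\Gamma'$ in the
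family with $|\Gamma'|\le e^{O(r)}$ and with no relation of length
at most $3r$. Let $Y$ be the cubic graph on
$\Gamma'\times\{0,1\}$ with an edge of colour $i$ from
$(\gamma',0)$ to $(\gamma't_i,1)$, for $i=1,2,3$. Its girth
exceeds $3r$.

Fix a reduced word $w$ that begins and ends with $t_0$ and
contains every reduced word of length two. Give each edge of $Y$
of colour $i$ the label
\[t_i\,w\,s_1\,w\,s_2\cdots w\,s_{30}\,w\,t_i,\]
where the $s_j$ are chosen uniformly from $S$, independently for
all $j$ and all edges. Every label is a reduced word.

Define a graph on $V(Y)\times\Gamma$ as follows. For an edge of
$Y$ from $a$ to $b$ with label $\omega$, join $(a,\gamma)$ to
$(b,\gamma\omega)$. Its trace is the walk determined by $\omega$,
and $\varphi(a,\gamma)$ is the vertex $o$ of $J_\gamma$. This
graph covers $Y$, so its girth exceeds $3r$. Property (i) holds,
because a trace of colour $i$ begins and ends in the $i$-th branch
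at $o$.\medskip

\noindent{\bf Narrow vertices.} Fix a non-backtracking walk of
length $3r$ in $Y$. Its edges are distinct. Lift it, starting with
a uniformly random second coordinate. The labels along it contain
$93r$ displayed occurrences of $w$. Let
$\gamma_1,\dots,\gamma_{93r}$ index the copies of $J$ at which
these occurrences begin, when read in the positive direction. We
list them in the order in which they are met.

The walk determined by $w$ meets every $\Gamma$-orbit of edges of
$B$, since $w$ contains all reduced words of length two. Also,
$\Gamma$ acts freely on the edges. Hence the trace crosses at
least $|A|r/|\Gamma|$ different edges, where $A$ is the set of the
$\gamma_j$.

The sequence $(\gamma_j)$ is a Markov chain with uniform initial
distribution. Its transitions between different labels are fixed
right translations. Each of the $90r$ transitions within a label
has the form $Q=UMU'$, where $U$ and $U'$ are fixed right
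translations. Let $A_0\subset\Gamma$ satisfy
$|A_0|\le9|\Gamma|/10$, and let $P$ be multiplication by the
indicator of $A_0$. Splitting $Q$ into the projection onto the
constants and the remainder gives
\[\|PQP\|\le\frac9{10}+\frac1{20}=\frac{19}{20}.\]
Thus $A\subset A_0$ with probability at most
$(19/20)^{90r}<4^{-3r}$.

There are at most $2^r$ sets $A_0$, and $3\cdot2^{3r-1}$ walks
from a given vertex of $Y$. So the expected proportion of narrow
vertices is at most
\[2^r\cdot3\cdot2^{3r-1}\cdot4^{-3r}\le2^{-r}.\]
Fix labels for which the proportion is at most $2^{-r}$. The same
bound then holds in some connected component, which we take as
$K$.
\end{proof}

\subsection{Proof of Proposition \ref{P:approx}}\label{S:assemble}

Take $B$ and $K$ from Lemma \ref{L:steer}, with $r$ large. Put
\[q=\left\lceil\exp\bigl(|V(K)|+r^3\bigr)\right\rceil,\qquad
g=\left\lfloor\frac{r\log q}{1000}\right\rfloor,\qquad
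D=\left\lfloor\frac{\log r}{2C_0^2}\right\rfloor,\]
\[\lambda=C_0(3r+2),\qquad
\Lambda=\left\lfloor\frac{\log q}{10}\right\rfloor.\]
For large $r$ we have $\Lambda\ge r\lambda$. Also
$2C_0D\le\girth(B)$ and $D<\girth(K)$.\smallskip

We apply the construction of Section \ref{S:cover} twice. First
apply it to $K$, with the alphabet $\Z_2$. Take one permutation to
be the transposition and all the others to be the identity. Call
the resulting cover $Z$. Here $\sum_vs_v(x)=1$ for every word $x$,
so all states of $Z$ are charged. Second, let $T=B(q,\pi)$, where
$\pi$ will be chosen below.

The vertices of $H$ are the pairs $(z,\xi)$ such that $z$ is a
state of $Z$ over some $a\in V(K)$, and $\xi$ is a state of $T$
over $\varphi(a)$. For each edge $ab$ of $K$, join $(z,\xi)$ to
the pair obtained by moving $z$ along $ab$ and moving $\xi$ along
the trace of $ab$. Then $H$ covers $Z$ and $K$, so it is simple
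and cubic. It has
\[N=|V(K)|\cdot2^{|V(K)|/2+1}\cdot q^{r/3+1}\]
vertices. Hence $(r/3)\log q\le\log N\le r\log q$. Moreover
$\log g=O(r)$. This proves (a).\medskip

\noindent{\bf Proof of (c).} A vertex of $H$ carries two words,
one indexed by $E(K)$ and one by $E(B)$. Let $F$ send it to their
concatenation, equipped with the Hamming distance. We realize this
distance in $\ell_1$ by replacing each symbol with one half of its
indicator vector. An edge of $H$ changes at most $C_0+1$ symbols,
which gives the upper bound.

Suppose that the words of $(z,\xi)$ and $(z',\xi')$ differ in
$k<D$ places. By Lemma \ref{L:convex}(ii), a walk of length at
most $k$ joins $z$ to $z'$ in $Z$. Its lift from $(z,\xi)$ ends at
some vertex $(z',\xi'')$. The states $\xi''$ and $\xi'$ lie over
the same vertex of $B$, and their words differ in at most
$(C_0+1)k<\girth(B)$ places. By Lemma \ref{L:convex}(i) they are
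equal. Thus the distance in $H$ is at most $k$. This proves (c),
for every choice of $\pi$.\medskip

\noindent{\bf Proof of (b).} Let $W$ consist of the vertices
$(z,\xi)$ of the following three kinds.
\begin{enumerate}
\item The vertex of $K$ below $z$ is narrow.

\item Some non-backtracking walk of length $\Lambda+C_0$ in $B$,
lifted from $\xi$, has an old step.

\item Some non-backtracking walk of length $g$ in $H$ from
$(z,\xi)$ has a trace which, lifted from $\xi$, has more than
$r/200$ unlucky steps.
\end{enumerate}

Suppose that a cycle of length at most $g$ avoids $W$. Its trace
lifts to a closed walk in $T$. Any $\lambda$ consecutive steps of
the trace contain the traces of $3r$ consecutive edges of the
cycle. Since the cycle has no vertex of the first kind, (P1)
holds. The walk in $T$ passes through the second coordinate of a
vertex of the cycle at least once in every $C_0$ steps. Since the
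cycle has no vertex of the second kind, (P2) holds. Lemma
\ref{L:return} now shows that the initial vertex of the cycle is
of the third kind, a contradiction.

It remains to make $W$ small. Vertices of the first kind have
proportion at most $2^{-r}$. Choose $\pi$ at random. For large $r$
and all $\ell\le C_0g$ we have
\[\frac{2\ell(\ell+2)^3}{q-\ell}\le q^{-3/4}.\]
By both parts of Lemma \ref{L:random}, the expected proportion of
vertices of the second kind is at most
\[q^{-1}+3\cdot2^{\Lambda+C_0}q^{-3/4}\le q^{-1/2}.\]
For the third kind it is at most
\[3\cdot2^g\,q^{-3r/800}\le3q^{-r/400}\le q^{-1/2}.\]
So for some $\pi$ we have
$|W|/N\le2^{-r}+2q^{-1/2}\le2^{-200D}$. This proves the
proposition.\qed

\subsection{Completion of the proof: removing the set $W$}\label{S:repair}

Take $H,W,F$ from Proposition \ref{P:approx}, with $D$ large. In
this section $c,C,C_1$ denote positive absolute constants; $c$ and
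$C$ may change from line to line.

Deleting $W$ destroys the short cycles. However, it lowers some
degrees, and it may leave distant vertices with close images. We
correct both defects and also bound the diameter.\medskip

\noindent{\bf Step 1: deletion and subdivision.} For $a\in V(H)$
put
\[h(a)=\max\{0,D-\dist_H(a,W)\}.\]
Delete the vertices of $W$. Replace each remaining edge $ab$ by a
path of length $1+\max\{h(a),h(b)\}$. The resulting graph $H_1$
has no cycle of length at most $g$. We call the vertices of
$V(H)\setminus W$ {\it original}.

Introduce new coordinate vectors $\mathbf e_a$ and
$\mathbf e_{ab}$ for the vertices and edges of $H$. For an
original vertex put $F_1(a)=F(a)+h(a)\mathbf e_a$. For a vertex
$x$ on the path replacing $ab$, interpolate affinely between
$F_1(a)$ and $F_1(b)$ and add $\tau(x)\mathbf e_{ab}$. Here
$\tau(x)$ is the distance from $x$ to the nearer end of the path.
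Adjacent vertices have images at distance at most an absolute
constant $C_1\ge1$. We claim that
\begin{equation}\label{E:F1}
\|F_1(x)-F_1(y)\|_1\ge
c\min\Bigl\{\sqrt{\dist_{H_1}(x,y)},\,D\Bigr\}.
\end{equation}

Let $x\ne y$, and denote the left-hand side by $k$. There are
three cases.

If $x$ and $y$ are original, then
\[k\ge\min\{\dist_H(x,y),D\}+h(x)+h(y)\ge1.\]
Suppose that $k<D$. A geodesic from $x$ to $y$ in $H$ then has
length at most $k-h(x)$. Since $h$ is $1$-Lipschitz, $h\le k<D$
along it, so it avoids $W$. Hence
$\dist_{H_1}(x,y)\le k(k+1)\le2k^2$.

If $x$ and $y$ are interior vertices of the same path, replacing
$ab$, then the coordinates $\mathbf e_a$ and $\mathbf e_b$ give
$k\ge\dist_{H_1}(x,y)/2$.

In the remaining case $k\ge\tau(x)+\tau(y)\ge1$, where $\tau=0$ on
original vertices. Move $x$ and $y$ to nearest original vertices.
Their images are then at distance at most $(1+C_1)k$, and the
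first case applies. This proves \eqref{E:F1}.\medskip

\noindent{\bf Step 2: restoring the degrees.} Call a vertex of
$H_1$ {\it deficient} if its degree is less than $3$. These are
the subdivision vertices and the remaining neighbours of $W$.
There are at most $2^{3D}|W|\le2^{-197D}N$ of them.

Among the vertices of $H$ at distance at least $100D$ from $W$,
choose a maximal set $\mathcal C$ with pairwise distances at least
$30D$. At most $3\cdot2^{100D}|W|\le N/2$ vertices are closer than
$100D$ to $W$. By maximality,
\[|\mathcal C|\ge\frac{N}{6\cdot2^{30D}}\ge2^{-31D}N.\]
The ball of radius $50D$ about $z\in\mathcal C$ was not changed in
Step 1. It induces a tree, since $g\ge200D$. Choose in it a vertex
$z'$ at distance $10D$ from $z$, and let $\mathcal C'$ be the set
of these vertices. The balls of radius $2D+1$ about the points of
$\mathcal C\cup\mathcal C'$ are disjoint induced trees and contain
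no deficient vertex.

As long as some vertex $y$ has degree less than $3$, join it to a
previously unused $z\in\mathcal C$ whose current distance from $y$
exceeds $g$. This is always possible. Indeed, we need at most
$3\cdot2^{-197D}N\le|\mathcal C|/2$ edges. All degrees stay at
most $4$, so a ball of radius $g$ has at most $4^{g+1}$ vertices.
Finally, $4^{g+1}<|\mathcal C|/3$ by Proposition
\ref{P:approx}(a). The resulting graph $H_2$ has degrees $3$ and
$4$, and girth greater than $g$.

Every vertex of $H_2$ is within distance $101D$ of $\mathcal C$.
For an original vertex at distance at least $100D$ from $W$ in
$H$, this follows from the maximality of $\mathcal C$. From any
other original vertex, follow a geodesic towards $W$ until a
deficient vertex is reached. This takes at most $100D$ steps, and
every deficient vertex is now adjacent to $\mathcal C$.\medskip

\noindent{\bf Step 3: bounding the diameter.} Choose a maximal
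subset $\mathcal C''\subset\mathcal C'$ with pairwise distances in
$H_2$ greater than $g$. It has at least $3$ elements. Attach a
balanced tree whose leaves are the points of $\mathcal C''$ and
whose other vertices are new and have degree $3$. We call this
tree the {\it hub}. Its diameter is $O(\log N)$. Let $H_3$ be the
resulting graph.

A cycle that uses an edge of the hub contains a path in $H_2$
between two different points of $\mathcal C''$. So
$\girth(H_3)>g$. Every vertex of $H_2$ is within distance $g+111D$
of $\mathcal C''$. Hence $H_3$ is connected and
$\diam(H_3)\le Cg$. Its degrees are $3$ and $4$.\medskip

\noindent{\bf Step 4: the embedding.} Call a vertex a {\it site}
if it belongs to $\mathcal C''$, or is a point of $\mathcal C$
used in Step 2. Fix $R\in\{D+1,\dots,2D\}$. Let $E_R$ be the set
of edges of $H_1$ that join a vertex at distance $R$ from a site
to a vertex at distance $R+1$ from it, with distances measured in
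$H_1$. The sets $E_R$ are pairwise disjoint.

Remove $E_R$ from $H_3$. The ball of radius $R$ about a site in
$\mathcal C$ becomes a tree hanging from a deficient vertex by one
edge. The hub, together with the balls about its leaves, becomes a
separate component, which is a tree.

Define the root $\bar x$ of a vertex $x$ as follows. If $x$ lies
in a hanging tree, $\bar x$ is the deficient vertex from which the
tree hangs. If $x$ lies in the component of the hub, $\bar x$ is
one fixed vertex of the hub. Otherwise $\bar x=x$. Let $P(x)$ be
the set of edges of the tree path from $x$ to $\bar x$. Define a
map into an $\ell_1$-sum by
\[F^R(x)=\begin{cases}
(0,\ D,\ \mathbf 1_{P(x)})&\text{in the component of the hub},\\
(F_1(\bar x),\ 0,\ \mathbf 1_{P(x)})&\text{elsewhere}.
\end{cases}\]
The ends of every edge outside $E_R$ have images at distance at
most $C_1$. Moreover, for all $x$ and $y$,
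\begin{equation}\label{E:FR}
\|F^R(x)-F^R(y)\|_1\ge
c\min\Bigl\{\sqrt{\dist_{H_3}(x,y)},\,D\Bigr\}.
\end{equation}
Indeed, if $\bar x=\bar y$, the left-hand side is the length of a
path from $x$ to $y$. If exactly one of the vertices is in the
component of the hub, it is at least $D$. Otherwise it equals
\[\|F_1(\bar x)-F_1(\bar y)\|_1+|P(x)|+|P(y)|,\]
and we use \eqref{E:F1}, the inequality
$\dist_{H_3}\le\dist_{H_1}$ on $V(H_1)$, and the subadditivity of
the square root.

We combine these maps by setting
\[\sigma(x,y)=\sum_{R=D+1}^{2D}
\left(1-\exp\left(-\frac{\|F^R(x)-F^R(y)\|_1}{D}\right)\right).\]
Each summand is an $\ell_1$-semimetric, by the following standard
argument (see \cite{DL97}). An $\ell_1$-semimetric on a finite set
is a nonnegative combination $\sum_A\alpha_A\delta_A$ of cut
semimetrics. Select each cut independently with probability
$1-e^{-\alpha_A/D}$, and form the partition generated by the
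selected cuts. The summand is the probability that this partition
separates $x$ and $y$. The separation semimetric of a partition
embeds into $\ell_1$, and so does an average of such semimetrics.

An edge $xy$ belongs to at most one $E_R$. So
$\sigma(x,y)\le C_1+1$ for adjacent vertices. By \eqref{E:FR} and
the inequality $1-e^{-t}\ge\frac12\min\{t,1\}$,
\[\sigma(x,y)\ge c\min\Bigl\{\sqrt{\dist_{H_3}(x,y)},\,D\Bigr\}\]
for all $x$ and $y$.\medskip

\noindent{\bf Step 5: making the graph cubic.} Split each vertex
of degree $4$ into two adjacent vertices of degree $3$, and call
the result $G$. This does not decrease the girth, and it increases
a distance $t$ to at most $2t+1$. Pull $\sigma$ back to $G$, add
the metric that equals $1$ on all distinct pairs, and divide by
$C_1+2$. We obtain $f:V(G)\to\ell_1$ with
\[c\min\Bigl\{\sqrt{\dist_G(x,y)},\,D\Bigr\}\le\|f(x)-f(y)\|_1
\le\dist_G(x,y).\]
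The graph $G$ has between $N/2$ and $10N$ vertices, girth greater
than $g$, and diameter at most $Cg$. Since $\log\log g\le CD$, the
left-hand side is at least $c\log\log(\dist_G(x,y)+e)$. Letting
$D\to\infty$ gives the sequence required in Theorem
\ref{T:main}.\qed

\section{Proofs of the two consequences}

Let $\rho(t)=c\log\log(t+e)$ be the function in \eqref{E:main}; we
may assume that $c\le1$. It is increasing and concave, and
$\rho(0)=0$. Therefore it is subadditive, and $t/\rho(t)$ is
non-decreasing. Recall also that the square root of an
$\ell_1$-metric on a finite set embeds isometrically into $\ell_2$
\cite{DL97}.

\begin{proof}[Proof of Theorem \ref{T:dist}]
The map $f_n$ is $1$-Lipschitz. Its inverse has Lipschitz constant
at most $Cg_n/\rho(Cg_n)$, because $\diam(G_n)\le Cg_n$. This
gives the bound on $c_1(G_n)$.

Choose $u_n:V(G_n)\to\ell_2$ with
$\|u_n(x)-u_n(y)\|_2=\|f_n(x)-f_n(y)\|_1^{1/2}$. It is
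$1$-Lipschitz, since nonzero graph distances are at least $1$. The
function $t/\sqrt{\rho(t)}$ is non-decreasing, so the inverse of
$u_n$ has Lipschitz constant at most $Cg_n/\sqrt{\rho(Cg_n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:coarse}]
Translate the maps so that $f_n(o_n)=0$, and place their ranges on
disjoint sets of coordinates. For $x\in V(G_n)$ put
$\Phi(x)=(f_n(x),n)\in\ell_1\oplus_1\mathbb R$. If $x\in V(G_n)$
and $y\in V(G_m)$ with $m\ne n$, then
\[\|\Phi(x)-\Phi(y)\|_1=\|f_n(x)\|_1+\|f_m(y)\|_1+|n-m|.\]
Subadditivity of $\rho$ and the inequality $\rho(t)\le t$ now
give, for all $x$ and $y$,
\[\rho(\dist_{G_\infty}(x,y))\le\|\Phi(x)-\Phi(y)\|_1\le
\dist_{G_\infty}(x,y).\]
Taking square roots, we embed every finite subset of $G_\infty$
into a Euclidean space with $\rho_1(t)=\sqrt{\rho(t)}$ and
$\rho_2(t)=\sqrt t$.

Let $X$ be an infinite-dimensional Banach space. By Dvoretzky's
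theorem \cite{Dvo61}, every finite-dimensional Euclidean space
embeds into $X$ with distortion at most $2$. So all finite subsets
of $G_\infty$ embed into $X$ with the same functions $\rho_1$ and
$2\rho_2$. Ostrovskii's theorem \cite[Theorem 1.3]{Ost12a} states
that a locally finite metric space with this property embeds
coarsely into $X$. It applies to $G_\infty$.
\end{proof}

\section{Relations with previous results}\label{S:previous}

By \cite{Ost12a} and Dvoretzky's theorem, a locally finite metric
space embeds coarsely into every infinite-dimensional Banach space
exactly when it embeds coarsely into a Hilbert space. Expanders
obstruct such embeddings; see \cite{Gro03}. It is natural to ask
how far large girth is an obstruction too. This topic is discussed
in \cite[Chapter 11]{Ost13}.\medskip

For Euclidean distortion the general lower bound is the following.

\begin{theorem}[\cite{LMN02}]
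If $G$ is a finite connected $k$-regular graph, $k\ge3$, of girth
$g$, then $c_2(G)\ge c\sqrt g$, where $c>0$ is absolute.
\end{theorem}

The conjectured bound $\Omega(g)$ holds for bounded degree
expanders, whose distortion is of order $\log|V(G)|$ by
\cite{LLR95}. For graphs of logarithmic girth, the conjecture
would have made Bourgain's bound $c_2(G)=O(\log|V(G)|)$
\cite{Bou85} sharp in every case. The problem of closing the gap
between $\sqrt g$ and $g$ is also raised in \cite{Lin02}. Theorem
\ref{T:dist} shows that the conjecture fails even when the girth
is logarithmic.\medskip

The closest earlier constructions are these.

\begin{theorem}[\cite{AGS12}]
There is a sequence of finite $4$-regular graphs with girth
tending to infinity whose coarse disjoint union embeds coarsely
into a Hilbert space.
\end{theorem}

\begin{theorem}[\cite{Ost12b}]
For each $k\ge3$ there is a sequence of finite $k$-regular graphs
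with girth tending to infinity that embed into $\ell_1$ with
uniformly bounded distortion.
\end{theorem}

Both use $\Z_2$-homology covers. Our auxiliary graph $Z$ is such a
cover, and Lemma \ref{L:convex} extends their argument with walls.
For a base graph of fixed degree at least $3$ with $m$ vertices,
the homology cover has $2^{\Theta(m)}$ vertices but girth only
$O(\log m)$. Its girth is therefore at most doubly logarithmic in
its size, and its diameter is at least exponential in its girth.
The random cover $T$ and Lemma \ref{L:return} are what allow us to
reach logarithmic girth. In return, the lower estimate in
\eqref{E:main} is much weaker than the bilipschitz estimate of
\cite{Ost12b}.\medskip

Sequences of graphs whose girth tends to infinity and whose
diameter is bounded by a constant multiple of the girth are called
dg-bounded in \cite{AB22}. They are the input of the group
constructions in \cite{Gro03,Osa20}. To our knowledge, it was open
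whether a dg-bounded sequence of cubic graphs can embed coarsely
into a Hilbert space. Theorem \ref{T:coarse} shows that it can. In
particular, logarithmic girth does not force a sequence of cubic
graphs to contain a family of expanders as subgraphs. By Willett's
theorem on graphs of large girth \cite{Wil11}, our sequence
nevertheless fails Yu's property A.

\end{document}
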